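\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\sem}[1]{[\![#1]\!]}
\newcommand{\scp}{\mathrm{sc}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\tr}[1]{\xrightarrow{#1}}

\begin{document}

\title{Star Height and Fixpoint Nesting Depth for Infinite Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We solve the star height problem for regular languages of infinite trees. Given such a language, one can compute the least number of nested least and greatest fixpoints needed to define it in the disjunctive $\mu$-calculus, with or without substitution. The algorithm runs in elementary time, applies to ranked trees and to Kripke structures, and also decides separation. The proof has two ingredients: (a) a finite abstraction of open formulas that is compatible with both kinds of fixpoints; (b) an online rule for discarding runs of a counter automaton that preserves bounded counters and infinitary acceptance together.
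\end{abstract}

\section{Introduction}

A classical way to measure a regular specification is to count how deeply its loops are nested. For regular expressions this is the \emph{star height}. Eggan~\cite{Eggan} asked in 1963 whether the least star height of a regular language can be computed. Hashiguchi~\cite{Hash} showed that it can, Kirsten~\cite{Kirsten} gave an elementary algorithm, and Colcombet and L\"oding~\cite{CLa} extended the result to finite trees.

The behaviour of a reactive system is an \emph{infinite} tree. Its description needs two kinds of loops: those that must be left eventually and those that may run forever. The corresponding expressions are the formulas of the \emph{disjunctive $\mu$-calculus}, built from letters, union, least fixpoints and greatest fixpoints. They define all regular languages of infinite trees~\cite{Niw}, and over Kripke structures they are a normal form for the modal $\mu$-calculus~\cite{JW}. Following~\cite{CLa}, one can count fixpoints in two ways. The \emph{nesting depth} counts all binders along a branch of the formula. The \emph{star height} treats substitution, which is the concatenation of trees, as free.

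We show that the minimum of either measure is computable for every regular language of infinite trees. More generally, given regular languages $L,K$ and a number $k$, we decide whether some formula of measure at most $k$ holds on all of $L$ and nowhere on $K$. If so, we construct one.

As for finite words, the question becomes one of \emph{limitedness}: does an automaton with counters accept all trees of $L$ with one common bound on the counters? The main technical difficulty is that a run with small counters need not be accepting, so that one cannot simply keep the cheapest run to each state. We resolve it by ranking runs with a single number whose digits interleave counter values with a record of progress towards acceptance.

\subsection{Related work}

The closest result is that of Colcombet and L\"oding~\cite{CLa}, who decide both measures for finite trees and least fixpoints. For infinite trees, the case $k=0$ over Kripke structures is Otto's theorem that modal definability of $\mu$-calculus formulas is decidable~\cite{Otto}. Jung and Ko\l odziejski~\cite{JK} treat the corresponding separation problem. Braquelaire and Courcelle~\cite{BC} compute the star height of a single regular tree. To our knowledge, no decision procedure for arbitrary regular languages of infinite trees has been published for any $k\geq1$.

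Limitedness over infinite trees is a recognised obstacle; see the discussion in~\cite{BCCP}. Decision procedures have been given for weak and quasi-weak automata~\cite{VB,KVB} and over trees with countably many branches~\cite{FHKS}. Our automata use arbitrarily many priorities on arbitrary trees, so these results do not apply and we prove what we need. A limitedness question also arises from the index problem~\cite{CLb,IL}. The index counts alternations between the two fixpoints and not their nesting, and we do not treat it here.

Several of our tools have precursors. The plan of letting a counter automaton guess an expression over a finite abstraction is Kirsten's~\cite{Kirsten}, and is also followed in~\cite{CLa}. For infinite words, Hofmann and Chen~\cite{HC} derive from a B\"uchi automaton a finite abstract domain on which infinite iteration can be evaluated without losing precision. Our abstraction plays that role for trees. Its elements record states and maximal priorities, like the types of Kobayashi and Ong~\cite{KO} and the profiles of Camino et al.~\cite{Camino}.

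Our limitedness game extends Boja\'nczyk's game for finite words~\cite{Boj}. We take from it the replacement of a bound by an $\omega$-regular condition, and the recovery of a bound from a finite-memory strategy. Comparing counter vectors as numbers with carries comes from~\cite{CLa,Boj}, and our record of progress is a variant of Safra's trees~\cite{Safra}. What we add is a way to combine the two in one order (Lemma~\ref{lem:prune}).

\subsection{Outline}

Section~\ref{sec:prelim} defines formulas, the two measures and cost automata. The definitions cover ranked trees and Kripke structures together.

Section~\ref{sec:lim} decides limitedness. We first prove a lemma about sequences of graphs: reading them one at a time, we can delete edges so that no path counts forever, while a bounded accepting path, if there is one, leaves some accepting path behind. We then define a finite game and prove it sound (Theorem~\ref{thm:gsound}) and complete (Theorem~\ref{thm:gcomp}) for limitedness.

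Section~\ref{sec:height} derives from an automaton for $K$ a finite abstraction of open formulas. We use it to build a cost automaton that guesses a formula of height $k$ avoiding $K$. This construction is again sound (Theorem~\ref{thm:sound}) and complete (Theorem~\ref{thm:comp}). Our main result, Theorem~\ref{thm:main}, follows in Section~\ref{sec:main}. The Appendix contains examples and the proofs of three routine lemmas.

\section{Formulas and Automata}\label{sec:prelim}

Fix a finite alphabet $\Sigma$. Trees are $\Sigma$-labelled and may be finite or infinite. We work in either of two settings.
\begin{itemize}
\item In the \emph{ranked setting}, a node whose letter has rank $r$ has children numbered $1,\dots,r$. The only \emph{matching} between two copies of $\{1,\dots,r\}$ is the identity.
\item In the \emph{modal setting}, a node has an arbitrary set of children. A \emph{matching} between sets $I$ and $J$ is a relation $Z\subseteq I\times J$ both of whose projections are onto. Letters are valuations of propositions, and a Kripke structure is identified with its unravelling.
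\end{itemize}
Formulas are given by
\[
\varphi ::= \bot \mid \top \mid X \mid \varphi\vee\varphi \mid a(\varphi_1,\dots,\varphi_r)\mid \mu X.\varphi\mid \nu X.\varphi\ .
\]
In the ranked setting $r$ is the rank of $a$. In the modal setting $r\geq0$ is arbitrary, and $a(\varphi_1,\dots,\varphi_r)$ means $a\wedge\bigwedge_i\Diamond\varphi_i\wedge\Box\bigvee_i\varphi_i$. We let $\sigma$ range over $\{\mu,\nu\}$.

We use the standard game semantics. A position of the \emph{evaluation game} consists of a node of the syntax tree of a closed formula and a node $v$ of a tree. Play starts at the two roots. Eve wins at $\top$, loses at $\bot$, and chooses at disjunctions. At $a(\varphi_1,\dots,\varphi_r)$ she loses unless $v$ has label $a$. Otherwise she picks a matching between $\{1,\dots,r\}$ and the children of $v$, Adam picks a pair $(i,v')$ in it, and play continues with $\varphi_i$ at $v'$. From a binder, play moves to its body. From a variable, play moves to the body of its binder, which is then said to be \emph{unfolded}.

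In all our games a player who cannot move loses. Eve wins an infinite play if the outermost binder unfolded infinitely often is a $\nu$. We write $\sem\varphi$ for the set of trees on which she has a winning strategy.

\begin{definition}[Nesting Depth and Star Height]
The nesting depth of a formula is the largest number of binders on a branch of its syntax tree. Let $F_k$ be the least set of formulas that is closed under capture-avoiding substitution, contains the \emph{basic} formulas $\bot$, $\top$, $X$, $X\vee Y$, $a(Y_1,\dots,Y_r)$, and, if $k>0$, contains $\sigma X.\varphi$ for all $\varphi\in F_{k-1}$. The star height of $\varphi$ is the least $k$ with $\varphi\in F_k$.
\end{definition}

The following description of $F_k$ is convenient. A \emph{$k$-scoping} of $\varphi$ assigns to each node $p$ of its syntax tree a list $\scp(p)$ of binder nodes. Put $\scp^+(p)=\scp(p)\,p$ if $p$ is a binder and $\scp^+(p)=\scp(p)$ otherwise. We require:
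\begin{itemize}
\item[(S1)] the root has the empty list, and every $\scp^+(p)$ has length at most $k$;
\item[(S2)] if $p'$ is a child of $p$, then $\scp(p')$ is a prefix of $\scp^+(p)$;
\item[(S3)] if a variable is free in the subformula at $p$ and bound by a binder $b$ above $p$, then $b$ occurs in $\scp(p)$.
\end{itemize}
The \emph{level} of $p$ is the length of $\scp(p)$. The \emph{index} of a binder $b$ is the length of $\scp^+(b)$. By (S1) and (S2), every list containing $b$ begins with $\scp^+(b)$.

\begin{lemma}\label{lem:scope}
A formula has star height at most $k$ if and only if it has a $k$-scoping.
\end{lemma}
The proof is in Appendix~\ref{app:proofs}. Note that nesting depth at most $k$ amounts to having a $k$-scoping with equality in (S2). We call such a scoping \emph{strict}.

We turn to automata. An \emph{event set} is a finite linear order $E$ in which each element is declared \emph{good}, \emph{bad} or \emph{counting}. Each counting event has a counter, initially $0$. An event $e$ resets the counters of all smaller events and increments its own counter, if it has one. We write $c\cdot e$ for the result of $e$ on a counter vector $c$. A sequence of events is \emph{$N$-bounded} if no counter ever exceeds $N$. The \emph{dominant} event of an infinite sequence is the largest event that occurs infinitely often. The sequence is \emph{good} if this event is good.

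\begin{definition}[Cost Automaton]
A cost automaton $\U$ consists of a finite set $U$ of states, initial states $U_0\subseteq U$, an event set $E$, and finitely many transitions. These are \emph{letter transitions} $u\tr{e}a(u_1,\dots,u_r)$ and \emph{silent transitions} $u\tr{e}u'$.
\end{definition}

The \emph{acceptance game} starts at the root in an initial state of Eve's choice. At $(u,v)$ she picks a transition from $u$. A silent transition leads to $(u',v)$. A letter transition must carry the label of $v$ and is played like a letter in a formula, leading to some $(u_i,v')$. The event is recorded when the new position is reached. A tree belongs to $L_N(\U)$ if Eve has a strategy under which she is never stuck, all plays are $N$-bounded, and all infinite plays are good. We call $\U$ \emph{limited on $L$} if $L\subseteq L_N(\U)$ for some $N$.

A \emph{parity automaton} has no counting events and no silent transitions. The languages of parity automata are the \emph{regular} languages. We use the following standard results.
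\begin{itemize}
\item[(R1)] Regular languages have decidable emptiness and are closed under complement. They are exactly the sets $\sem\varphi$, and in the modal setting exactly the sets definable in the full modal $\mu$-calculus. The test and the translations take elementary time~\cite{Rabin,Niw,JW,AN}.
\item[(R2)] In a parity game with finitely many priorities on any graph, every position is won by one of the players. Each player has one positional strategy that wins from all of that player's winning positions~\cite{EJ,Ziel}.
\item[(R3)] In a game on a finite graph with an $\omega$-regular winning condition, one player has a finite-memory winning strategy. If the condition is a Boolean combination of languages of B\"uchi automata, the winner and the strategy can be computed in elementary time~\cite{BL,Thomas}.
\end{itemize}

\section{Limitedness}\label{sec:lim}

\subsection{Online Pruning}

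Fix a finite set $U$ with $n$ elements, a subset $S_0\subseteq U$ and an event set $E$. A \emph{graph} is a subset of $U\times E\times U$. Given graphs $G_1,G_2,\dots$, a \emph{$G$-path} is a finite or infinite sequence $u_0e_1u_1e_2\dots$ with $u_0\in S_0$ and $(u_{i-1},e_i,u_i)\in G_i$. We apply the terminology for event sequences to paths.

\begin{lemma}[Pruning]\label{lem:prune}
For every $N$ there is a rule that chooses subgraphs $H_i\subseteq G_i$, where $H_i$ depends only on $G_1,\dots,G_i$, with the following properties. Writing $S_i$ for the set of targets of $H_i$, all sources of $H_i$ lie in $S_{i-1}$, and:
\begin{itemize}
\item[(a)] every $N$-bounded $G$-path with $i$ edges ends in $S_i$;
\item[(b)] no infinite $H$-path has a counting dominant event;
\item[(c)] if some infinite $G$-path is $N$-bounded and good, then some infinite $H$-path is good.
\end{itemize}
\end{lemma}

Example~\ref{ex:prune} in the Appendix shows why one can give precedence neither to counters nor to acceptance.

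\begin{proof}
\emph{Records.} Each state of $S_i$ carries a \emph{record} $x=(x_1,\dots,x_h)$ of natural numbers. Its cells are divided into blocks, one for each event, with larger events further left. A bad event has no cells. A counting event has one cell, called a counter. A good event has $n+1$ cells. This determines $h$. Put
\[
B=\max(N+1,\,2nh+2)\ .
\]
The numbers $0,\dots,B-2$ are \emph{names}, and $B-1$ is the \emph{blank}. The block of a good event $e$ holds a nonempty word of names, the \emph{$e$-address}, padded on the right with blanks. For $0\leq l\leq h$ define
\[
[x]_l=\sum_{m\leq l}x_mB^{\,l-m}\ ,
\]
and call $|x|=[x]_h$ the \emph{weight} of $x$. Counters are allowed to exceed $B-1$, so the cells of $x$ need not be the digits of $|x|$ in base $B$. The states of $S_0$ start with all counters $0$ and all addresses equal to the one-letter word $0$.

\smallskip\noindent\emph{The rule.} Round $i$ begins with the choice of a \emph{fresh} name $f$. It is the least name that is not congruent modulo $B$ to any of the numbers
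\begin{equation}\label{eq:fresh}
\lfloor |x|/B^{h-l}\rfloor\quad\text{and}\quad\lfloor |x|/B^{h-l}\rfloor+1\ ,
\end{equation}
where $1\leq l\leq h$ and $x$ is the record of a state of $S_{i-1}$. At most $2nh<B-1$ names are excluded, so $f$ exists. Three steps follow.
\begin{enumerate}
\item \emph{Extension.} Each edge $(u,e,u')\in G_i$ with $u\in S_{i-1}$ turns the record of $u$ into a candidate for $u'$. Blocks to the left of the block of $e$ are unchanged. If $e$ is counting, its counter is incremented. If $e$ is good, $f$ is appended to the $e$-address. To the right of the block of $e$, all counters become $0$ and all addresses become the one-letter word $f$.
\item \emph{Selection.} Each $u'$ that has a candidate of weight less than $B^h$ takes one of least weight. The edges that produced the chosen candidates, one for each such $u'$, form $H_i$.
\item \emph{Contraction.} For each good $e$, let $A_e$ be the set of $e$-addresses in the chosen records. If such an address has a nonempty prefix outside $A_e$, replace it by the shortest such prefix $\beta$, and say that $(e,\beta)$ \emph{flashes}. In each record that has changed, reset all counters to the right of the leftmost changed cell.
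\end{enumerate}
After contraction, the set of $e$-addresses in use is closed under nonempty prefixes. It has at most $n$ elements, so addresses have length at most $n$ and there is room for the next extension.

\smallskip\noindent\emph{Proof of (b).} Suppose that an infinite $H$-path has a counting dominant event $e$. Once larger events have stopped, the addresses to the left of the counter of $e$ can only get shorter along the path. They are therefore eventually constant. From then on this counter is never reset, so it tends to infinity. But selected records have weight less than $B^h$.

\smallskip\noindent\emph{A criterion for good paths.} We claim:
\begin{quote}
$(*)$ If $(e,\beta)$ flashes infinitely often and the last name of $\beta$ is fresh only finitely often, then some infinite $H$-path is good.
\end{quote}
Say that a record is \emph{in $\beta$} if $\beta$ is a prefix of its $e$-address. Consider a round in which the last name of $\beta$ is not fresh. If a state ends this round in $\beta$, then its unique $H$-predecessor was in $\beta$, and the edge between them has an event at most $e$. Some state is in $\beta$ after each flash. By K\"onig's lemma there is an infinite $H$-path that eventually stays in $\beta$ and sees no event above $e$. At each late flash its $e$-address is cut from a longer word to $\beta$. Between two such flashes the address must grow, which requires the event $e$. So $e$ is dominant, proving $(*)$.

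\smallskip\noindent\emph{Comparison with a bounded path.} Let $\rho$ be an $N$-bounded $G$-path. We follow a pair $(x,z)$ along $\rho$. The vector $z$ holds the true counter values of $\rho$ in its counter cells and $B-1$ in all other cells. The vector $x$ is the record of the current state of $\rho$. In the extension step $z$ is updated and $x$ becomes the candidate produced by the next edge of $\rho$. The vector $x$ is then replaced by the selected record, and finally contracted. For $0\leq l\leq h$ put
\[
\delta_l=\left\lceil\frac{|x|-|z|}{B^{h-l}}\right\rceil .
\]
All cells of $z$ are less than $B$. Hence $[z]_l+\delta_l=\lceil(|x|-y)/B^{h-l}\rceil$, where $y=\sum_{m>l}z_mB^{h-m}$ satisfies $0\leq y<B^{h-l}$. This gives the first two of the following facts, and the third is the identity for nested ceilings.
\begin{itemize}
\item[(i)] The number $[z]_l+\delta_l$ is one of the two numbers in~(\ref{eq:fresh}).
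\item[(ii)] We have $\delta_l\geq[x]_l-[z]_l$, with equality if $x_m\leq z_m$ for all $m>l$.
\item[(iii)] For $l\geq1$ we have $\delta_{l-1}=\lceil\delta_l/B\rceil$.
\end{itemize}
By (iii), a step that does not increase $\delta_l$ increases none of $\delta_0,\dots,\delta_l$. Let $h_e$ be the number of cells belonging to events $\geq e$. The three steps act as follows.
\begin{itemize}
\item \emph{Extension by $e$ does not increase $\delta_l$ for $l\leq h_e$.} The difference $[x]_{h_e}-[z]_{h_e}$ does not increase: a counting event adds $1$ to both terms, and a good event replaces a blank of $x$ by a name. Afterwards $x_m\leq z_m$ for all $m>h_e$. Now use the inequality in (ii) before the step and the equality after it.
\item \emph{Selection increases no $\delta_l$,} since it does not increase $|x|$.
\item \emph{A contraction whose leftmost changed cell in $x$ is $m$ does not increase $\delta_l$ for $l<m$.} It preserves $[x]_{m-1}$, and afterwards $x_j\leq z_j$ for all $j\geq m$. Again use (ii), which also shows that after this step
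\begin{equation}\label{eq:clean}
[x]_{m-1}=[z]_{m-1}+\delta_{m-1}\ .
\end{equation}
\end{itemize}

\noindent\emph{Proof of (a).} Initially $\delta_0\leq0$, and no step increases $\delta_0$. By induction, the candidate produced by each edge of $\rho$ has weight at most $|z|<B^h$. So the target of that edge receives a record.

\smallskip\noindent\emph{Proof of (c).} Let $\rho$ be infinite and $N$-bounded with good dominant event $g$, and suppose that no $H$-path is good. Consider only rounds after the last event of $\rho$ above $g$. In these rounds the first $h_g$ cells of $z$ are constant, and for $l\leq h_g$ neither extension nor selection increases $\delta_l$.

We show by induction on $l\leq h_g$ that $\delta_l$ is eventually unchanged by every step. By (ii) it is bounded below. It can increase only in a contraction whose leftmost changed cell in $x$ is some $m\leq l$. So it suffices to show that each $m\leq l$ plays this role only finitely often.

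Suppose that $m$ does so infinitely often. It lies in the block of a good event $e$. Each time, some $(e,\beta)$ flashes, where the nonempty word $\beta$ fills the cells of that block up to $m-1$. By the induction hypothesis, $[z]_{m-1}+\delta_{m-1}$ is eventually a constant $\theta$. Address cells are less than $B$, so by~(\ref{eq:clean}) the word $\beta$ eventually consists of the last digits of $\theta$ in base $B$. Thus one fixed pair $(e,\beta)$ flashes infinitely often, and the last name of $\beta$ is $\theta\bmod B$. By (i), applied at the start of each round, this name is eventually never fresh. Now $(*)$ gives a good $H$-path, a contradiction. This completes the induction.

Finally, take a round in which $\rho$ has event $g$, so late that $\delta_0,\dots,\delta_{h_g}$ no longer change. Extension writes the fresh name $f$ into some cell $l\leq h_g$, and afterwards $x_m\leq z_m$ for all $m>l$. By (ii),
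\[
[z]_l+\delta_l=[x]_l\equiv f\pmod B\ .
\]
The left side had the same value at the start of the round. By (i), the name $f$ was then excluded from being fresh. This contradiction proves (c). \qed
\end{proof}

\subsection{The Limitedness Game}

Silent transitions can be removed by the next lemma, proved in Appendix~\ref{app:proofs}.

\begin{lemma}\label{lem:silent}
From a cost automaton $\U$ with $n$ states one can compute a cost automaton $\U'$ without silent transitions such that $L_N(\U)\subseteq L_N(\U')\subseteq L_{2n(N+2)}(\U)$ for all $N$.
\end{lemma}

Moreover, $\U$ is limited on a regular language $L$ if and only if its disjoint union with a parity automaton for the complement of $L$ is limited on the set of all trees, and the bounds are the same. So let $\U$ have no silent transitions, and let us ask whether it is limited on all trees.

The \emph{limitedness game} is played by Spoiler and Prover. Its positions are sets $S\subseteq U$, starting with $S_0=U_0$. A round consists of two moves.
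\begin{enumerate}
\item Spoiler picks a letter $a$ and graphs $G^1,\dots,G^r$ with sources in $S$. In the ranked setting $r$ is the rank of $a$. In the modal setting $r\geq0$ and the graphs are distinct. The list must \emph{block} $S$: for every transition $u\tr{e}a(u_1,\dots,u_m)$ with $u\in S$ and every matching $Z$ between $\{1,\dots,m\}$ and $\{1,\dots,r\}$, some $(i,j)\in Z$ satisfies $(u,e,u_i)\in G^j$.
\item Prover picks $j\in\{1,\dots,r\}$ and a graph $H\subseteq G^j$. The new position is the set of targets of $H$.
\end{enumerate}
Prover wins an infinite play, in which she has chosen $H_1,H_2,\dots$, if no infinite $H$-path has a counting dominant event and some infinite $H$-path is good. The arena is finite. A B\"uchi automaton can guess a path and its dominant event, so (R3) applies.

\begin{theorem}[Soundness]\label{thm:gsound}
Suppose that Prover has a winning strategy with $m$ memory states, where the memory includes the position. Then $L_M(\U)$ contains all trees for $M=m|U|$.
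\end{theorem}
\begin{proof}
First, all finite $H$-paths in plays of this strategy are $M$-bounded. Otherwise some path has $M+1$ edges with the same counting event $e$ and no larger event between them. Two of these edges, in rounds $i<i'$, lead to the same state of $\U$ and the same memory state. Spoiler can then repeat his moves of rounds $i+1,\dots,i'$ forever. This creates an $H$-path with dominant event $e$, so Prover loses.

Now fix a tree $t$. Extend the positions of the acceptance game to triples $(u,v,c)$, where $c$ is a counter vector with entries at most $M$, initially zero. After a transition with event $e$, Eve must choose a new such vector $c'$ with $c'\geq c\cdot e$ componentwise. She wins the good infinite plays. This is a parity game. The chosen vectors dominate the true counter values, so $t\in L_M(\U)$ if she wins from some initial state.

Suppose that she does not. By (R2), Adam has a positional strategy that wins from all initial states. We use it to defeat Prover's strategy.

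Spoiler keeps a node $v$ of $t$, initially the root. For $u\in S$, let $c(u)$ be the componentwise maximum of the counter vectors of the $H$-paths that currently end in $u$. Its entries are at most $M$. Spoiler maintains this invariant: every $H$-path, with each state $u$ replaced by the triple $(u,v,c(u))$ of its round, is the sequence of positions of a play that follows Adam's strategy and has the same events.

For a child $v'$ of $v$, let $G^{v'}$ consist of the edges $(u,e,u_i)$ with the following property: $u\in S$, and at $(u,v,c(u))$ Adam answers $(i,v')$ to some transition $u\tr{e}a(u_1,\dots)$ and some matching. Spoiler plays the label $a$ of $v$ and these graphs, omitting repetitions in the modal setting. Adam is never stuck, so the list blocks $S$. In the modal setting we use here that a matching with the list pulls back to a matching with the children.

Prover picks a graph of the list and a subgraph $H$, and Spoiler moves to a corresponding child. Let $c'$ denote the new maxima. Events act monotonically on each counter separately. Hence $c'(u')\geq c(u)\cdot e$ for all $(u,e,u')\in H$, so Eve may choose $c'(u')$ and the invariant is preserved.

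Thus Spoiler is never stuck, and no infinite $H$-path is good. This contradicts the choice of Prover's strategy. \qed
\end{proof}

\begin{theorem}[Completeness]\label{thm:gcomp}
If $L_N(\U)$ contains all trees for some $N$, then Prover wins.
\end{theorem}
\begin{proof}
Otherwise Spoiler has a winning strategy. Consider the finite plays of this strategy in which Prover chooses the indices $j$ arbitrarily, and obtains each $H$ by applying Lemma~\ref{lem:prune} to the sequence $G_1,G_2,\dots$ of graphs she has picked. These plays are the nodes of a tree $t$. A node is labelled with Spoiler's next letter and has one child for each index $j$.

Let Eve follow a strategy witnessing $t\in L_N(\U)$. Adam ensures that the play is a $G$-path for the graphs along the current branch. He can always continue. Indeed, the path so far is $N$-bounded, so by Lemma~\ref{lem:prune}(a) its last state lies in the current position $S$, and blocking provides an answer to Eve's move.

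Eve is never stuck either. So the play is an infinite, $N$-bounded, good $G$-path. By parts (b) and (c) of the lemma, Prover wins the play given by its branch, a contradiction. \qed
\end{proof}

\begin{corollary}\label{cor:lim}
Given a cost automaton and a regular language $L$, one can decide in elementary time whether the automaton is limited on $L$, and if so compute a bound.
\end{corollary}

\section{Star Height and Nesting Depth}\label{sec:height}

We now look for formulas that avoid a regular language $K$. If $K$ is empty then $\top$ will do. Otherwise fix a parity automaton $\A$ for $K$ with states $Q$, one initial state $q_0$ and event set $P$. After deleting useless states and transitions, every state accepts some tree. We add to $P$ a new least event $0$, which is good.

\subsection{Parity Abstraction}

The \emph{joint game} of a possibly open formula $\varphi$ tests whether $\varphi$ and $\A$ have a common model. A position consists of a node of $\varphi$ and a state $q$. At $a(\varphi_1,\dots,\varphi_r)$, Eve picks a transition $q\tr{e}a(q_1,\dots,q_m)$ and a matching between $\{1,\dots,r\}$ and $\{1,\dots,m\}$. Adam picks a pair $(i,j)$ in it, the event $e$ is recorded, and play continues at $(\varphi_i,q_j)$. The other nodes are played as in the evaluation game, keeping the state and recording $0$.

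At a free variable $X$ in state $q$, play stops with the \emph{exit} $(X,e,q)$. Here $e$ is the largest event recorded, or $0$ if there is none. Eve wins an infinite play if it is good and its outermost infinitely often unfolded binder is a $\nu$. A strategy is \emph{admissible} if each of its maximal plays is won by Eve or ends in an exit.

\begin{definition}[Abstraction]
The abstraction $\alpha(\varphi)$ is the set of pairs $(q,R)$ such that $R$ is the set of exits of some admissible strategy starting at the root of $\varphi$ in state $q$. We write $\varphi\sqsubseteq\psi$ if for every $(q,R)\in\alpha(\varphi)$ there is $(q,R')\in\alpha(\psi)$ with $R'\subseteq R$.
\end{definition}

Fix variables $X_1,X_2,\dots$. If the free variables of $\varphi$ are among $X_1,\dots,X_j$, then $\alpha(\varphi)$ belongs to the finite set
\[
\D_j=\mathcal{P}\bigl(Q\times\mathcal{P}(\{X_1,\dots,X_j\}\times P\times Q)\bigr)\ .
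\]
Note that $\D_0\subseteq\D_1\subseteq\cdots$. In the joint game we also allow each $d\in\D_j$ as a constant. At $d$ in state $q$, Eve picks $R$ with $(q,R)\in d$ and Adam picks $(X,e,q')\in R$. The event $e$ is recorded, and play continues as at an occurrence of $X$ in state $q'$. An enclosing binder may bind this $X$.

Clearly $\sqsubseteq$ is a preorder, and
\[
\alpha(d)=d\ ,\qquad\alpha(\bot)=\emptyset\ ,\qquad\alpha(\varphi\vee\psi)=\alpha(\varphi)\cup\alpha(\psi)\ .
\]
In the modal setting, deleting repeated arguments from $a(d_1,\dots,d_r)$ gives a formula that is $\sqsubseteq$ the original one. Indeed, given a matching for the short list, Eve pulls it back to the long list and treats all copies of an argument alike.

The relation $\varphi\sqsubseteq d$ is decidable. For each $(q,R)$, use (R3) to test whether there is an admissible strategy from $q$ with all exits in $R$. If there is, check that $d$ contains some $(q,R')$ with $R'\subseteq R$.

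The abstraction loses nothing as far as $K$ is concerned. Let $d_K=\{(q,\emptyset)\mid q\neq q_0\}\in\D_0$. The following lemma is proved in Appendix~\ref{app:proofs}.

\begin{lemma}\label{lem:joint}
A closed formula $\varphi$ without constants satisfies $\sem\varphi\cap K=\emptyset$ if and only if $\varphi\sqsubseteq d_K$.
\end{lemma}

The abstraction is also compatible with all operations, including both fixpoints.

\begin{lemma}\label{lem:cong}
If $\varphi\sqsubseteq\psi$, then $C[\varphi]\sqsubseteq C[\psi]$ for every context $C$ with one hole, even if $C$ binds variables of $\varphi$ and $\psi$.
\end{lemma}
\begin{proof}
Take an admissible strategy for $C[\varphi]$. Eve plays on $C[\psi]$ while maintaining a shadow play of this strategy. Outside the hole the two plays make the same moves.

Suppose that they enter the hole in state $q$. The continuation of the given strategy, stopped at the free variables of $\varphi$, is admissible for $\varphi$. Let $R$ be its set of exits. Eve follows an admissible strategy for $\psi$ from $q$ whose exits lie in $R$. If play never leaves the hole, she wins. If it leaves, she extends the shadow play by a passage through $\varphi$ with the same exit.

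Corresponding passages have the same largest event. Hence every exit of the new strategy is an exit of the old one. An infinite play in which all passages end has the same dominant event as its shadow, and unfolds the same binders of $C$. In both plays the outermost binder unfolded infinitely often belongs to $C$, because every passage ends by unfolding a binder above the hole. So Eve wins this play too. \qed
\end{proof}

\subsection{The Height Automaton}

We define a cost automaton $\U_k$ that guesses a formula while it reads a tree. Its states are $\top$ and the pairs $(s,d)$, where
\[
s=(\sigma_1,d_1)\cdots(\sigma_j,d_j)\ ,\qquad 0\leq j\leq k\ ,\qquad d_i\in\D_i\ ,\qquad d\in\D_j\ .
\]
The stack $s$ lists the kinds of the binders in scope and abstractions of their bodies. The value $d$ bounds the current subformula. We write $s|_i$ for the first $i$ entries of $s$. The initial state is $(\epsilon,d_K)$. The events are
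\[
\gamma_0>\mu_1>\nu_1>\gamma_1>\dots>\mu_k>\nu_k>\gamma_k>\tau\ .
\]
The $\gamma_i$ are counting, the $\mu_i$ are bad, and the $\nu_i$ and $\tau$ are good. The state $\top$ has a silent loop with event $\tau$. The other transitions are given in Figure~\ref{fig:aut}. The automaton $\U_k^{\circ}$ is the same, except that \textsc{Leave} is allowed only with $i=j$.

\begin{figure}[h]
\[
\begin{array}{l@{\qquad}l@{\qquad}l@{\qquad}l}
\text{Rule}&\text{Condition}&\text{Event}&\text{Target}\\[2pt]\hline\\[-8pt]
\textsc{Top}&\top\sqsubseteq d&\tau&\top\\[3pt]
\textsc{Letter}&a(d'_1,\dots,d'_r)\sqsubseteq d,\ \ d'_i\in\D_j&\gamma_j&a((s,d'_1),\dots,(s,d'_r))\\[3pt]
\textsc{Enter}&\sigma X_{j+1}.d'\sqsubseteq d,\ \ d'\in\D_{j+1},\ \ j<k&\gamma_j&(s\,(\sigma,d'),\,d')\\[3pt]
\textsc{Repeat}&X_i\sqsubseteq d,\ \ 1\leq i\leq j&\mu_i\text{ or }\nu_i&(s|_i,\,d_i)\\[3pt]
\textsc{Leave}&d'\sqsubseteq d,\ \ d'\in\D_i,\ \ 0\leq i\leq j&\gamma_i&(s|_i,\,d')
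\end{array}
\]
\caption{Transitions from $(s,d)$, where $s$ has length $j$. The event of \textsc{Repeat} is $\mu_i$ if $\sigma_i=\mu$ and $\nu_i$ otherwise. In the modal setting the arguments in \textsc{Letter} are distinct.}
\label{fig:aut}
\end{figure}

\begin{theorem}[Soundness]\label{thm:sound}
For every $N$ one can construct a closed formula $\Phi_N$ of star height at most $k$ such that $L_N(\U_k)\subseteq\sem{\Phi_N}$ and $\sem{\Phi_N}\cap K=\emptyset$. The same holds for $\U_k^\circ$ and nesting depth.
\end{theorem}
\begin{proof}
For a state $(s,d)$ and a counter vector $c=(c_0,\dots,c_k)$ we define a formula $\Phi(s,d,c)$ without constants. It is $\bot$ if some $c_i$ exceeds $N$. Otherwise it is the disjunction of $\bot$ and one formula for each transition from $(s,d)$:
\[
\begin{array}{l@{\qquad}l}
\textsc{Top}&\top\\
\textsc{Letter}&a\bigl(\Phi(s,d'_1,c\cdot\gamma_j),\dots,\Phi(s,d'_r,c\cdot\gamma_j)\bigr)\\
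\textsc{Enter}&\sigma X_{j+1}.\,\Phi(s\,(\sigma,d'),d',c\cdot\gamma_j)\\
\textsc{Repeat}&X_i\\
\textsc{Leave}&\Phi(s|_i,d',c\cdot\gamma_i)\ .
\end{array}
\]
The recursion terminates because $c$ increases lexicographically. By induction, the free variables of $\Phi(s,d,c)$ are among $X_1,\dots,X_j$. By induction and Lemma~\ref{lem:cong}, $\Phi(s,d,c)\sqsubseteq d$. So $\Phi_N=\Phi(\epsilon,d_K,0)$ is closed, and it avoids $K$ by Lemma~\ref{lem:joint}.

Give the nodes created for an occurrence of $\Phi(s,d,c)$ the list of the binders that pushed the entries of $s$. The $i$th of these is the nearest enclosing binder of $X_i$. This is therefore a $k$-scoping, and Lemma~\ref{lem:scope} bounds the star height. For $\U_k^\circ$ the scoping is strict.

Let $t\in L_N(\U_k)$. In the evaluation game Eve copies her accepting strategy. When the automaton is in state $(s,d)$ with counters $c$, she is at an occurrence of $\Phi(s,d,c)$. Only \textsc{Repeat} needs checking. It takes the evaluation game to $\Phi(s|_i,d_i,c')$, where $c'$ is the counter vector just after the $i$th entry was pushed. That push had event $\gamma_{i-1}$, so $c'_i=\dots=c'_k=0$. No event $\geq\gamma_{i-1}$ has occurred since, as the entry is still on the stack. Hence the counter vector after \textsc{Repeat} is again $c'$.

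The counters never exceed $N$, so Eve is never stuck. She wins if \textsc{Top} is used. Any other infinite play has a dominant event $\nu_i$. Then the $i$th stack entry is eventually never removed. Its binder is a $\nu$, is unfolded infinitely often, and encloses all other binders unfolded from then on. So Eve wins. \qed
\end{proof}

\begin{theorem}[Completeness]\label{thm:comp}
Let $\varphi$ be a closed formula with $m$ nodes such that $\sem\varphi\cap K=\emptyset$. If its star height is at most $k$, then $\sem\varphi\subseteq L_{2m}(\U_k)$. If its nesting depth is at most $k$, then $\sem\varphi\subseteq L_{2m}(\U_k^\circ)$.
\end{theorem}
\begin{proof}
Fix a $k$-scoping, strict in the second case. We may assume that no $X_i$ occurs in $\varphi$. For a node $p$, let $\varphi_p$ be the subformula at $p$ with each free variable renamed to $X_i$, where $i$ is the index of its binder. By (S3) this renaming is injective, and $d_p=\alpha(\varphi_p)$ lies in $\D_j$, where $j$ is the level of $p$. Let $s_p$ be the stack that has, for each binder in $\scp(p)$, the entry $(\sigma,d_{p'})$ given by its kind $\sigma$ and its body $p'$.

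Let $t\in\sem\varphi$. Eve simulates a winning strategy for the evaluation game, representing the node $p$ by the state $(s_p,d_p)$. She reaches the state of the root by \textsc{Leave}, which Lemma~\ref{lem:joint} permits. At $\top$ she uses \textsc{Top}. A move from $p$ to $p'$ is simulated in two parts. The first part depends on $p$.
\begin{itemize}
\item At a disjunction she does nothing. Note that $d_{p'}\sqsubseteq d_p$.
\item At a letter $a$ with children $p_1,\dots,p_r$ she uses \textsc{Letter}. Lemma~\ref{lem:cong} gives $a(d_{p_1},\dots,d_{p_r})\sqsubseteq d_p$. In the modal setting she deletes repeated arguments, plays the image of her matching, and lifts Adam's answer to a pair of the original matching.
\item At a binder of kind $\sigma$ and level $j$ she uses \textsc{Enter} with $d'=d_{p'}$. Up to the name of the bound variable, $\varphi_p$ is $\sigma X_{j+1}.\varphi_{p'}$. So Lemma~\ref{lem:cong} gives $\sigma X_{j+1}.d_{p'}\sqsubseteq d_p$.
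\item At a variable whose binder has index $i$ we have $\varphi_p=X_i$, and she uses \textsc{Repeat}.
\end{itemize}
In the second part she uses \textsc{Leave} to reach $(s_{p'},d_{p'})$, as (S2) allows. For a strict scoping this removes no stack entry.

We bound the counters. The event $\gamma_i$ occurs only on arrival at, or departure from, a node of level $i$. Between two visits to such a node $p$, a binder strictly above $p$ is unfolded. The first such unfolding is at a variable that is free in the subformula at $p$. By (S3) its binder has index at most $i$, so the event is larger than $\gamma_i$. Each node thus contributes at most two increments between resets, and all plays are $2m$-bounded.

It remains to check acceptance. Plays that reach the state $\top$ are good. In any other infinite play, let $b$ be the outermost binder unfolded infinitely often. It is a $\nu$; let $i$ be its index. Eventually the play stays in the body of $b$. A binder can enter the scope only when the play passes through its node, and $b$ is in scope whenever it is unfolded. So eventually $b$ is always in scope. From then on no event above $\nu_i$ occurs, and $\nu_i$ is dominant. \qed
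\end{proof}

\subsection{Decision procedure and complexity}\label{sec:main}

\begin{theorem}\label{thm:main}
In both the ranked and the modal setting, the following problem is decidable. Given regular languages $L,K$ and a number $k$, is there a closed formula $\varphi$ of star height at most $k$ with
\[
L\subseteq\sem\varphi\qquad\text{and}\qquad\sem\varphi\cap K=\emptyset\ ?
\]
If so, one can construct such a formula. The time is elementary in $k$ and the size of the input. The same holds for nesting depth.
\end{theorem}
\begin{proof}
We may assume $K\neq\emptyset$. By Theorems~\ref{thm:sound} and~\ref{thm:comp}, such a formula exists if and only if $\U_k$ is limited on $L$. Corollary~\ref{cor:lim} decides this and yields a bound $N$. We output $\Phi_N$. For nesting depth use $\U_k^\circ$.

The set $\D_k$ has $2^{|Q|2^{k|P||Q|}}$ elements. Hence $\U_k$ has doubly exponentially many states and at most triply exponentially many potential transitions. Each is tested by solving elementarily many finite games. So $\U_k$ and $N$ are computed in elementary time. The recursion defining $\Phi_N$ has depth at most $(N+1)^{k+1}$, so $\Phi_N$ has elementary size. \qed
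\end{proof}

\begin{corollary}
The least star height and the least nesting depth of a formula defining a given regular language of infinite trees are computable in elementary time. In particular, for either measure, every formula of the modal $\mu$-calculus can be converted into an equivalent disjunctive formula of least measure.
\end{corollary}
\begin{proof}
Let $K$ be the complement of the language and try $k=0,1,\dots$. By (R1), the search stops after elementarily many steps. \qed
\end{proof}

\section{Conclusions}

We have shown that star height and fixpoint nesting depth are computable for all regular languages of infinite trees. This extends the two theorems of Colcombet and L\"oding~\cite{CLa} to infinite trees and greatest fixpoints. For disjunctive formulas it also extends Otto's theorem~\cite{Otto} from depth zero to every depth.

The two halves of the proof are independent. The abstraction reduces the infinitely many subformulas one might use to finitely many values, which leaves only their size to be bounded. The pruning lemma reduces the existence of such a bound to a finite game. That lemma concerns sequences of graphs and makes no reference to trees or formulas.

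We have not tried to optimise the running time, and the exact complexity remains to be determined. Our results also do not cover minimisation among formulas with unrestricted conjunction. There the two sides of a conjunction must hold in the same tree, and the joint game does not enforce this.

\appendix
\section{Examples}

\begin{example}
If all letters have rank one, trees are infinite words. The formula
\[
\mu X.\bigl(a(X)\vee\mu Y.(b(Y)\vee\nu Z.c(Z))\bigr)
\]
defines $a^*b^*c^\omega$ and has nesting depth three. Its star height is one, since it arises by substitution from $\mu X.(a(X)\vee X')$, $\mu Y.(b(Y)\vee Y')$ and $\nu Z.c(Z)$. The formula $\nu X.\mu Y.(a(Y)\vee b(X))$ defines $(a^*b)^\omega$. Its star height is two, because (S3) puts the outer binder in the scope of the inner one.
\end{example}

\begin{example}\label{ex:prune}
Take events $1<2<3$, which are bad, counting and good respectively. Let $U=\{p,q\}$, $S_0=\{p\}$ and $N=1$.

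First let every $G_i$ consist of $(p,1,p)$, $(p,3,q)$ and $(q,2,p)$. The path alternating between $p$ and $q$ is $1$-bounded and good. A rule that prefers smaller counters always enters $p$ by its loop. It keeps no good path, violating part (c) of Lemma~\ref{lem:prune}.

Now let $G_1$ consist of $(p,1,p)$ and $(p,3,q)$, and let all later graphs consist of $(p,1,p)$, $(p,1,q)$ and $(q,2,q)$. A rule that prefers paths with more good events always enters $q$ by its loop after the first round. It keeps a path that counts forever, violating part (b).

In our rule the $3$-address is more significant than the counter. A large enough counter nevertheless carries into the digits of the address and cancels its advantage.
\end{example}

\section{Proofs}\label{app:proofs}

\begin{proof}[of Lemma~\ref{lem:scope}]
We construct scopings by induction on the definition of $F_k$. In a basic formula all lists are empty. For $\sigma X.\varphi$, put the new binder in front of all lists of a $(k-1)$-scoping of $\varphi$. For a substitution of $\psi$ into $\varphi$, the remaining nodes of $\varphi$ and the nodes of each copy of $\psi$ keep their lists. Condition (S2) holds because the root of $\psi$ has the empty list. Condition (S3) holds because no variable is captured.

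For the converse, use induction on $k$ and then on the size of $\varphi$. Consider the topmost non-root nodes with the empty list. Their subformulas inherit $k$-scopings, so they lie in $F_k$. By (S3), none of their free variables is bound above them. Replace them by fresh variables to obtain $\varphi'$. Then $\varphi$ arises from $\varphi'$ by capture-avoiding substitutions, and it suffices to show $\varphi'\in F_k$.

If the root is not a binder, all its children have the empty list and $\varphi'$ is basic. If the root is a binder $b$, then $k\geq1$ and the lists of all other retained nodes begin with $b$. Delete $b$ from these lists and give the new leaves the empty list. This is a $(k-1)$-scoping of the body of $\varphi'$. So the body lies in $F_{k-1}$, and $\varphi'\in F_k$. \qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:silent}]
A \emph{segment} is a sequence of silent transitions followed by one letter transition. For each segment from $u$ to $a(u_1,\dots,u_r)$ with largest event $e$, give $\U'$ the transition $u\tr{e}a(u_1,\dots,u_r)$.

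Call $u$ \emph{idle} if silent transitions lead from $u$ to a silent cycle whose largest event is good. Add a new state $u_\top$ and a new good event $g$. From $u_\top$ and from every idle state, add transitions with event $g$ to $a(u_\top,\dots,u_\top)$ for all letters $a$. In the modal setting use both zero arguments and one argument.

A strategy for $\U$ determines, from the start and after each letter transition, either a segment or an infinite silent path. If the strategy is accepting, the second case occurs only at an idle state. Replacing each segment by its largest event preserves $N$-boundedness and the dominant event. Hence $L_N(\U)\subseteq L_N(\U')$.

Conversely, each transition obtained from a segment is obtained from one of length at most $2n$. Each idle state has a witnessing path and cycle of total length at most $2n$. Eve simulates $\U'$ with these, repeating the cycle forever when $\U'$ uses $g$. Consider a stretch of the resulting play with no event above a counting event $e$. It contains at most $N$ complete segments in which $e$ occurs. The rest consists of at most two pieces, each of which is part of a segment or of the final silent path and contains $e$ at most $2n$ times. So the play is $2n(N+2)$-bounded. \qed
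\end{proof}

\begin{proof}[of Lemma~\ref{lem:joint}]
A closed formula has no exits. So $\varphi\not\sqsubseteq d_K$ means that Eve wins the joint game from $q_0$.

Suppose that $t\in\sem\varphi\cap K$, and fix winning strategies in the evaluation game and in the acceptance game of $\A$ on $t$. In the joint game Eve keeps a node $v$ of $t$ and follows both. At a letter they provide a transition and two matchings $Z_1,Z_2$ with the children of $v$. She plays this transition and the matching
\[
\{(i,j)\mid (i,v')\in Z_1\text{ and }(j,v')\in Z_2\text{ for some child }v'\}\ .
\]
After Adam's choice she moves to a witnessing child. The condition on binders holds by the first strategy. An infinite play with infinitely many letters is good by the second strategy. Any other infinite play has dominant event $0$ and is good as well.

Conversely, fix a winning strategy in the joint game. We build a tree from the empty play and the plays of this strategy that end with Adam's choice at a letter. From each such play, the strategy determines all moves up to the next letter, if there is one. In that case the node gets this letter and has one child for each pair in Eve's matching. Otherwise play reaches $\top$ or continues forever without a letter. We then put at this node a tree accepted from the current state of $\A$.

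On the resulting tree Eve copies the joint strategy in both the evaluation game and the acceptance game. She matches the child $(i,j)$ with $i$ in the first and with $j$ in the second. On an inserted tree she wins the evaluation game without reading a letter, and the acceptance game by the choice of that tree. All other plays are projections of plays of the joint strategy, so she wins them too. Hence the tree lies in $\sem\varphi\cap K$. \qed
\end{proof}

\end{document}
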